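\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{conventions}{Conventions}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sep}{\mathrm{sep}}
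\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title{Length and Monodromy of F-Modules in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $I$ be an ideal of $\Z[x_1,\ldots,x_n]$. We show that for all large $p$, the $\DD$-module length of $H^j_I(\overline{\F}_p[x])$ is at most that of $H^j_I(\C[x])$, and that the supports of its composition factors are reductions of supports of complex composition factors. This is a case of a comparison theorem between unit $\FF$-modules and holonomic $\DD$-modules. We apply the same comparison to an arbitrary smooth projective family in characteristic zero. We show that for large $p$, the geometric monodromy on the $\F_p$-\'etale cohomology of its reduction mod $p$ is semisimple, with no more constituents than the complex monodromy. If the complex monodromy is dense in a symplectic or orthogonal group, we show that the mod $p$ monodromy group contains the special linear group and has bounded index in the general linear group.
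\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $R=k[x_1,\ldots,x_n]$, and write
\[
\FF=R\{F\}/(Fr-r^pF\,|\,r\in R).
\]
An $\FF$-module $M$ is \textit{unit} if its structure morphism $F^*M\to M$ is bijective. A unit module is also a module over the ring $\DD$ of differential operators on $R$, and if it is finitely generated over $\FF$, then it has finite length over $\DD$ \cite{Lyu97}. The basic examples are the localizations $R_f$ and the local cohomology modules $H^j_I(R)$. Over $\C$, the same modules have finite length because they are holonomic \cite{Lyu93}.

\begin{dfn}
In either characteristic, a simple $\DD$-module has exactly one associated prime, so its support is irreducible. If $M$ is a $\DD$-module of finite length whose composition factors have supports $Y_1,\ldots,Y_\ell$, the \textit{support cycle} of $M$ is the formal sum $\cyc(M)=[Y_1]+\cdots+[Y_\ell]$.
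\end{dfn}

\begin{ex}\label{introex}\phantom{.}
\begin{enumerate}[(i)]
\item Let $f=xy-m$ for an integer $m\neq 0$. Then $R_f$ has length $2$ over $\C$, and length $4$ if $p$ divides $m$.
\item Let $f=x^3+y^3+z^3$. Then $R_f$ has length $4$ over $\C$. It has length $3$ if $p\equiv 1 \pmod 3$ and length $2$ if $p\equiv 2\pmod 3$, according as the cubic curve is ordinary or supersingular (see \cite{Bit}).
\item Let $f=y^2z-x(x-z)(x-tz)$. Along the $t$-axis, this hypersurface is a family of cones over cubic curves. Frobenius degenerates at $(p-1)/2$ supersingular values of $t$, which have no counterpart over $\C$.
\end{enumerate}
\end{ex}

Lewis \cite{Lew} has introduced a Bernstein dimension and multiplicity for $\FF$-modules, and has shown that finitely generated unit modules have the least possible dimension. Her multiplicity can vanish on nonzero unit modules, so it does not control their composition factors. A bound on the length in terms of degrees was found by Katzman, Ma, Smirnov, and Zhang \cite{KMSZ}, who also give a version for $H^j_I(R)$.

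\begin{theorem*}[Katzman, Ma, Smirnov, Zhang; 2018]
In every characteristic, the $\DD$-module $R_f$ has length at most $(\deg f+1)^n$.
\end{theorem*}

For a hypersurface with an isolated singularity and $p\gg0$, Bitoun \cite{Bit} computed the length from a resolution of singularities, and proposed comparing it with the length of the complex module $\DD\cdot f^{-1}$; see also \cite{BS}, \cite{MO}. We will prove that for an arbitrary ideal, the holonomic module over $\C$ controls the composition factors in all large characteristics. The language of reduction mod $p$ is fixed in the conventions below.

\begin{theorem*}\textbf{\ref{lc}}
Let $I$ be an ideal of $\C[x_1,\ldots,x_n]$. For almost all points $s$ of positive characteristic,
\[
\cyc\big(H^j_I(k[x])\big)\ \leq\ \cyc\big(H^j_I(\C[x])\big)_s .
\]
In particular, the $\DD$-module length of $H^j_I(k[x])$ is at most that of $H^j_I(\C[x])$. Likewise, $\cyc(k[x]_f)\leq\cyc(\DD\cdot f^{-1})_s$.
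\end{theorem*}

A composition series in characteristic $p$ need not lift to characteristic zero, so the proof cannot proceed by lifting. In Section 2, we recall that a unit module contracts under Frobenius onto a finite-dimensional subspace, a \textit{nucleus}, and we show that a nucleus distinguishes the terms of any chain of submodules after a Frobenius twist. For modules that come from geometry, a single finitely generated module $V$ in characteristic zero supplies a nucleus for all $p$ at once. In Section 3, we use this to pass from chains in infinitely many characteristics to one chain in characteristic zero.

\begin{theorem*}\textbf{\ref{compare}}
Let $H$ be a module over the Weyl algebra with coefficients in a finitely generated ring $A\subseteq\C$, and let $V\subseteq H$ be a finitely generated $A$-submodule that generates a holonomic submodule $\langle V\rangle$ of $H_\C$. For almost all $s$, every unit $\FF$-module $M$ that admits a horizontal map $H_k\to M$ carrying $V_k$ onto a nucleus satisfies $\cyc(M)\leq\cyc(\langle V\rangle)_s$.
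\end{theorem*}

Over a field, finitely generated unit $\FF$-modules correspond to Galois representations over $\F_p$, and our comparison becomes a statement about monodromy. Let $f:X\to S$ be a smooth projective morphism of smooth connected complex varieties, with connected fibers. Let $L$ be the function field of the reduction $S_k$, and consider
\[
U_s=H^i_{\text{\'et}}(X_{L^\sep},\F_p),\qquad p=\operatorname{char}k,
\]
as a representation of $\Gamma_s=\operatorname{Gal}(L^\sep/L)$. It is not a reduction of the complex monodromy representation. Its dimension is at most the Hodge number $h=h^{0,i}$, and it ramifies along a locus that moves with $p$, as in Example \ref{introex}(iii).

\begin{theorem*}\textbf{\ref{semisimple}}
For almost all $s$, the representation $U_s$ is semisimple, and $U_s\otimes k$ has at most as many irreducible summands as the local system $R^if_*\C$.
\end{theorem*}

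\begin{theorem*}\textbf{\ref{big}}
Let $i\geq 1$ and $h\geq1$, and let $P$ be the primitive cohomology of degree $i$ of a fiber. Suppose that the Zariski closure of the complex monodromy contains $\Sp(P)$ if $i$ is odd, and that it contains $\SO(P)$, with $\dim P>2h$, if $i$ is even. There is a constant $r$ such that for almost all $s$, the space $U_s$ has dimension $h$, and the image of $\Gamma_s$ contains $\SL_h(\F_p)$ and has index at most $r$ in $\GL_h(\F_p)$.
\end{theorem*}

For elliptic curves, this is essentially a theorem of Igusa \cite{Igu68}. Analogues in every characteristic are known for certain moduli spaces, notably those of abelian varieties \cite{FC} and of curves \cite{Eke}, \cite{AP}, by arguments that use the geometry of those spaces. Theorem \ref{big} applies, for instance, to every curve in the moduli space of abelian varieties whose monodromy is dense in $\Sp_{2g}$. For general families in a fixed characteristic $p$, Cadoret, Hui, and Tamagawa \cite{CHT} proved semisimplicity with $\F_\ell$ coefficients for large $\ell\neq p$, and D'Addezio \cite{DA} described the algebraic monodromy groups attached to slope filtrations. Neither result determines the monodromy with $\F_p$ coefficients.

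\begin{remark}
Nuclei are due to Anderson \cite{And}, and the same degree estimate underlies \cite{BMS} and \cite{Bli}. Our use of Frobenius descent follows \cite{ABL}. That one module in characteristic zero generates local cohomology modulo almost every prime is the key observation of \cite{BBLSZ}. For ultraproducts as a bridge between characteristics, see \cite{Sch}. Lemma \ref{hasse}, on the zeros of the Hasse invariant, adapts an argument of Igusa \cite{Igu58} and Ogus \cite{Ogu}, and may be known to experts.
\end{remark}

\begin{remark}
Example \ref{introex}(i) shows that some primes must be excluded, and our proofs do not bound them. We also do not decide when equality holds in Theorem \ref{lc}. As Example \ref{introex}(ii) suggests, this involves the distribution of ordinary primes.
\end{remark}

\begin{conventions}
Modules are left modules. The letter $A$ denotes a finitely generated subring of $\C$ over which the objects under discussion are defined, and we use the same symbol for an object and its model over $A$. A \textit{point} is a homomorphism $s:A\to k$ to an algebraically closed field of some characteristic $p>0$. Base change along $s$ is denoted by a subscript $k$ or $s$. A statement holds for \textit{almost all} $s$ if there is a nonzero $a\in A$ such that it holds whenever $s(a)\neq0$. For objects defined over a number field, this excludes finitely many $p$. We enlarge $A$ whenever convenient. This is harmless, because if $A\subseteq A'$ and $0\neq a'\in A'$, then almost every point of $A$ extends to a point of $A'$ that does not kill $a'$ \cite[Prop.~5.23]{AM}. An integral complex variety has integral reduction for almost all $s$, and we reduce a cycle term by term.
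\end{conventions}

\section{Frobenius digits}
In this section, $R=k[x_1,\ldots,x_n]$, $M$ is a unit $\FF$-module, and $q=p^e$. Let $\N^n_{<q}$ be the set of exponent vectors with all entries less than $q$. The monomials $x^v$ with $v\in\N^n_{<q}$ form a basis of $R$ over $R^q$.

\begin{dfn}
Every $u\in M$ has a unique expression
\[
u=\sum_{v\in\N^n_{<q}}x^vF^e(u_v),\qquad u_v\in M.
\]
We call the $u_v$ the \textit{digits} of $u$ of level $e$.
\end{dfn}

Digits are additive, they commute with $\FF$-linear maps of unit modules, and $(g^qu)_v=gu_v$ for $g\in R$. We have $\DD=\bigcup_e\End_{R^q}(R)$, and $\delta\in\End_{R^q}(R)$ acts on $M$ by $\delta(gF^e(u))=\delta(g)F^e(u)$. On localizations and local cohomology modules, this is the usual action \cite[Sec.~5]{Lyu97}.

\begin{lem}[Frobenius descent]\label{descent}
Let $N$ be a $\DD$-submodule of $M$, and let $N^{[e]}=\{u\in M\,|\,F^e(u)\in N\}$. Then $N^{[e]}$ is a $\DD$-submodule, and an element of $M$ lies in $N$ if and only if all of its digits of level $e$ lie in $N^{[e]}$.
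\end{lem}
\begin{proof}
Given $\delta\in\DD$, define $\delta'\in\DD$ by $\delta'(\sum x^vg_v^q)=\sum x^v\delta(g_v)^q$. Then $\delta'F^e=F^e\delta$ on $M$, which gives the first claim. The $R^q$-linear operator that sends $x^v$ to $1$ and the other basis monomials to $0$ sends $u$ to $F^e(u_v)$, which gives the second.
\end{proof}

\begin{dfn}
A \textit{nucleus} of $M$ is a finite-dimensional $k$-subspace $V\subseteq M$ such that for each $u\in M$ and all $e\gg0$, depending on $u$, every digit of $u$ of level $e$ lies in $V$.
\end{dfn}

\begin{ex}\label{locnucleus}
Let $0\neq f\in R$ have degree at most $d$. Then $\{g/f\,|\,\deg g\leq d\}$ is a nucleus of $R_f$. Indeed, for $q\geq m$ we have $g/f^m=gf^{q-m}F^e(1/f)$. If $gf^{q-m}=\sum x^vg_v^q$, then the digits of $g/f^m$ are the fractions $g_v/f$, and $q\deg g_v\leq\deg g+qd$. So $\deg g_v\leq d$ as soon as $q>\deg g$. Note that this description does not involve $p$.
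\end{ex}

\begin{lem}\label{separate}
Let $V$ be a nucleus of $M$, let $N\subseteq N'$ be $\DD$-submodules, and let $\mathfrak{p}$ be an associated prime of $N'/N$. For all $e\gg0$, there is a $w\in V\cap N'^{[e]}$ with $(N^{[e]}:_Rw)=\mathfrak{p}$.
\end{lem}
\begin{proof}
Choose $u\in N'$ with $(N:_Ru)=\mathfrak{p}$. For $e\gg0$, its digits lie in $V\cap N'^{[e]}$. By Lemma \ref{descent}, we have $gu_v\in N^{[e]}$ for all $v$ if and only if $g^qu\in N$, that is, if and only if $g\in\mathfrak{p}$. So $\mathfrak{p}=\bigcup_{}^{}\mathfrak{p}=\bigcap_v(N^{[e]}:_Ru_v)$, and a prime that is a finite intersection of ideals is one of them.
\end{proof}

In particular, a module with a nucleus $V$ has length at most $\dim V$ over $\DD$.

\section{Comparing characteristics}
In this section, $R$ is an \'etale algebra over $A[x_1,\ldots,x_n]$, and
\[
\WW=\bigoplus_{\alpha\in\N^n}R\,\partial^\alpha,\qquad [\partial_i,\partial_j]=0,\qquad [\partial_i,g]=\partial g/\partial x_i .
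\]
A $\WW$-module is an $R$-module with an integrable connection, and we call $\WW$-linear maps \textit{horizontal}. The ring $\WW_\C$ is the ring of differential operators on $R_\C$, and every $\DD$-module over $R_k$ is in particular a $\WW_k$-module. See \cite{HTT} for holonomic modules and characteristic varieties.

\begin{dfn}
A \textit{holonomic pair} $(H,V)$ consists of a $\WW$-module $H$ and a finitely generated $A$-submodule $V\subseteq H$ such that $\langle V\rangle:=\WW_\C V\subseteq H_\C$ is holonomic. We write $V_k$ for the image of $V\otimes_Ak$ in $H_k$. A \textit{marked chain} of length $m$ in $H_k$ is a chain of $\WW_k$-submodules $N_0\subseteq\cdots\subseteq N_m$, together with elements
\[
w_a\in (V_k\cap N_a)\setminus N_{a-1},\qquad 1\leq a\leq m.
\]
\end{dfn}

The module $H_k$ usually has infinite length over $\WW_k$, since the $x_i^p$ are central. Marked chains behave much better.

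\begin{theorem}\label{chains}
Let $(H,V)$ be a holonomic pair. For almost all $s$, every marked chain in $H_k$ has the following properties.
\begin{enumerate}[(i)]
\item Its length is at most the length of $\langle V\rangle$.
\item If each ideal $\mathfrak{p}_a=(N_{a-1}:_{R_k}w_a)$ is prime, with zero set $Z_a$, then $\sum_a[Z_a]\leq\cyc(\langle V\rangle)_s$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first enlarge $A$. Let $K$ be its fraction field. We may assume that a composition series of $\langle V\rangle$ is defined over $K$. If $E$ is one of its factors over $K$, then $\End(E)\otimes_K\C$ embeds in $\End(E_\C)=\C$. Hence $\End(E)=K$, and by the density theorem $E$ remains simple over every extension field of $K$.

The characteristic variety of $\langle V\rangle$ has finitely many irreducible components $\Lambda_b$, each conic of dimension $n$. Let $Y_b$ be the projection of $\Lambda_b$ to $\operatorname{Spec}R_\C$. We may assume that these varieties, and the supports of the composition factors, are defined over $A$ and have integral fibers of constant dimension. We may also assume that $\Lambda_{b,s}$ projects onto $Y_{b,s}$, and that $\bigcup_b\Lambda_{b,s}$ is the zero set of a fixed finite set $\Sigma\subseteq R[\xi_1,\ldots,\xi_n]$ of homogeneous polynomials.

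Suppose that (i) or (ii) is false. For each nonzero $c\in A$, choose a point $s_c$ with $s_c(c)\neq0$, and a marked chain at $s_c$ that violates the property in question. Let $\cU$ be an ultrafilter on $A\setminus\{0\}$ that contains the set of nonzero multiples of each $c$. We say ``for most $s$'' to mean ``for $s=s_c$, with $c$ ranging over a member of $\cU$.'' The ultraproduct $\K$ of the fields $k$ is algebraically closed, and $A\to\K$ is injective. In particular, $p$ exceeds any given bound for most $s$.

The marks of a chain are linearly independent, so its length is at most the number of generators of $V$. We may therefore assume that all of our chains have the same length $m$. Let $T=\WW_\K V\subseteq H_\K$. There is a natural $\WW_\K$-linear map from $H_\K$ to the ultraproduct of the modules $H_k$. Let $\widetilde N_a\subseteq T$ be the preimage of the ultraproduct of the $N_a$. Write each $w_a$ as a $k$-linear combination of a fixed finite generating set of $V$. The coefficients define elements of $\K$, and thus an element $\widetilde w_a\in T$, which lies in $\widetilde N_a\setminus\widetilde N_{a-1}$. So
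\[
\widetilde N_0\subsetneq\widetilde N_1\subsetneq\cdots\subsetneq\widetilde N_m\subseteq T.
\]
Since $T$ has the same length as $\langle V\rangle$, this proves (i).

For (ii), fix $a$. We first locate $Z_a$. Let $\sigma\in\Sigma$. It vanishes on the characteristic variety of $\WW_\K\widetilde w_a$, so some power $\sigma^N$ is the principal symbol of an operator $\delta$ with $\delta\widetilde w_a=0$. Let $j$ be the order of $\delta$. Choosing representatives for its coefficients gives operators $\delta_s$ with $\delta_sw_a=0$ for most $s$. For any $g\in\mathfrak{p}_a$, we have
\[
\sum_{l=0}^j(-1)^l\binom jl g^{j-l}\delta_s\,g^l=\pm\, j!\,\sigma(dg)^N .
\]
Every term on the left carries $w_a$ into $N_{a-1}$. When $p>j$, it follows that $\sigma(dg)\in\mathfrak{p}_a$. So for most $s$, every $\sigma\in\Sigma$ vanishes on the conormal bundle of the smooth locus of $Z_a$. That bundle is irreducible of dimension $n$, so its closure is some $\Lambda_{b,s}$. Consequently there is one index $b$ such that $Z_a=Y_{b,s}$ for most $s$.

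An element $g\in R_\K$ carries $\widetilde w_a$ into $\widetilde N_{a-1}$ if and only if its representatives vanish on $Y_{b,s}$ for most $s$. By \L o\'s's theorem, this says that $g$ vanishes on $Y_{b,\K}$. The ideal of $Y_{b,\K}$ is thus an associated prime of $\widetilde N_a/\widetilde N_{a-1}$, and hence of one of its composition factors. That factor has support $Y_{b,\K}$. Different values of $a$ give different factors in a composition series of $T$. So $\sum_a[Z_a]\leq\cyc(\langle V\rangle)_s$ for most $s$, contrary to the choice of the chains.
\end{proof}

\begin{theorem}\label{compare}
Let $R=A[x_1,\ldots,x_n]$, and let $(H,V)$ be a holonomic pair. For almost all $s$, the following holds. If $M$ is a unit $\FF$-module over $R_k$, and $\gamma:H_k\to M$ is a horizontal map such that $\gamma(V_k)$ is a nucleus, then
\[
\cyc(M)\leq\cyc(\langle V\rangle)_s .
\]
\end{theorem}
\begin{proof}
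Let $0=N_0\subset\cdots\subset N_m=M$ be a composition series over $\DD$, and let $\mathfrak{p}_a$ be the associated prime of $N_a/N_{a-1}$. Choose $e$ so large that Lemma \ref{separate} applies to every step. We obtain $w_a\in V_k$ with $\gamma(w_a)\in N_a^{[e]}$ and $(N_{a-1}^{[e]}:\gamma(w_a))=\mathfrak{p}_a$. The submodules $\gamma^{-1}(N_a^{[e]})$ and the elements $w_a$ form a marked chain with colon ideals $\mathfrak{p}_a$, and Theorem \ref{chains}(ii) applies.
\end{proof}

\section{The composition factors of a local cohomology module}

\begin{theorem}\label{lc}
Let $f_1,\ldots,f_t\in\C[x_1,\ldots,x_n]$ be nonzero generators of an ideal $I$. Let $T^j$ be the $\DD$-submodule of $H^j_I(\C[x])$ generated by the image of the Koszul cohomology $H^j(f_1,\ldots,f_t;\C[x])$. For almost all $s$,
\[
\cyc\big(H^j_I(k[x])\big)\leq\cyc(T^j)_s\leq\cyc\big(H^j_I(\C[x])\big)_s .
\]
Likewise, if $0\neq f\in\C[x]$, then $\cyc(k[x]_f)\leq\cyc(\DD\cdot f^{-1})_s$ for almost all $s$.
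\end{theorem}
\begin{proof}
Let $\check C^\bullet$ be the \v Cech complex of $f_1,\ldots,f_t$ over $A[x]$. For $J\subseteq\{1,\ldots,t\}$, write $f_J=\prod_{i\in J}f_i$. The modules
\[
B^j=\bigoplus_{|J|=j}\{g/f_J\,|\,\deg g\leq\deg f_J\}
\]
form a subcomplex of finite free $A$-modules. Let $H=H^j_I(A[x])$, and let $V\subseteq H$ be the image of the cocycles of $B^j$. Then $\langle V\rangle\subseteq T^j$, so $(H,V)$ is a holonomic pair. The natural map $\gamma:H_k\to H^j_I(k[x])$ is horizontal.

For almost all $s$, the complex $B^\bullet_k$ embeds in $\check C^\bullet_k$, and by generic freeness its cocycles are spanned by the cocycles of $B^\bullet$. Let $u$ be a cocycle of $\check C^j_k$. The differential is $\FF$-linear, so the digits of $u$ are cocycles, and they represent the digits of the class of $u$. By Example \ref{locnucleus}, they lie in $B^j_k$ at all large levels. So $\gamma(V_k)$ is a nucleus, and Theorem \ref{compare} applies. For the last claim, take $H=A[x]_f$ and $V=\{g/f\,|\,\deg g\leq\deg f\}$.
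\end{proof}

\begin{cor}
For almost all $s$, every associated prime of $H^j_I(k[x])$ defines the reduction of the support of a composition factor of $H^j_I(\C[x])$. If $H^j_I(\C[x])$ is a simple $\DD$-module, then $H^j_I(k[x])$ is simple or zero.
\end{cor}
\begin{proof}
An associated prime of a $\DD$-module of finite length is associated to one of its composition factors. Both claims now follow from Theorem \ref{lc}.
\end{proof}

\begin{ex}
In Example \ref{introex}(ii), the module $\DD\cdot f^{-1}$ has length $3$ \cite{BS}, so our bound is attained whenever $p\equiv1\pmod 3$. In Example \ref{introex}(iii), the complex hypersurface is equisingular along the $t$-axis away from $t=0,1$, and no complex composition factor is supported at any other point of the axis. So for large $p$, no composition factor of $R_f$ is supported at a supersingular point.
\end{ex}

\section{\'Etale cohomology and the Gauss--Manin connection}
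For the rest of the paper, $f:X\to S$ is a smooth projective morphism of smooth connected complex varieties, with connected fibers of dimension $d$. Let $n=\dim S$, and fix a degree $i$. The notation $L$, $\Gamma_s$, $U_s$ is that of the introduction, and we abbreviate $U_s\otimes_{\F_p}k$ to $U_k$. A subscript ``sep'' denotes base change to $L^\sep$.

Shrinking $S$ changes neither $L$ nor the complex monodromy group. By Noether normalization, we may therefore assume that $S$ is open in a projective variety $\bar S$ with a finite map $\nu:\bar S\to\PP^n$, and that $S=\nu^{-1}(S_0)$ is \'etale over an affine open set $S_0\subseteq\mathbb{A}^n$. Extend $f$ to a projective morphism $\bar f:\bar X\to\bar S$. Choose models over $A$, write $S=\operatorname{Spec}R$, and let
\[
\cH=H^i_{\mathrm{dR}}(X/S),\qquad Q=H^i(X,\cO_X)=\cH/\Fil^1\cH,\qquad \rho:\cH\twoheadrightarrow Q .
\]
The Gauss--Manin connection makes $\cH$ a $\WW$-module. We may assume that the Hodge sheaves are locally free and that the Hodge spectral sequence degenerates over $A$, so that all of these objects commute with base change. We will use three standard facts about the fiber at $s$.
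\begin{enumerate}[(a)]
\item The map $g\mapsto g^p$ from $\cO_{X_k}$ to the de Rham complex induces a $p$-linear map $\iota:Q_k\to\cH_k$, and $\rho\iota$ is the Frobenius action $F$ on $Q_k$. The values of $\iota$ are horizontal, since $\iota$ factors through the de Rham cohomology of $X_k$ over $k$.
\item The de Rham cohomology carries an increasing conjugate filtration $C_\bullet$, and the inverse Cartier operator gives isomorphisms $F^*\gr^b_{\Fil}\cong C_b/C_{b-1}$. These are compatible with pullbacks, cup products, and traces. The isomorphism $F^*Q_k\cong C_0$ is induced by $\iota$. See \cite[Sec.~2.3]{Kat72}.
\item By Artin--Schreier theory, $U_s$ is the set of fixed points of $F$ on $Q_\sep$. The map $U_s\otimes L^\sep\to Q_\sep$ is injective, and it is bijective if the matrix of $F$ is invertible over $L$. See \cite{Kat73}.
\end{enumerate}
The map $F$ is bijective on $U_k$ and commutes with $\Gamma_s$. We obtain a $k$-linear map
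\[
c:U_k\to\cH_\sep,\qquad c(\xi)=\iota(F^{-1}\xi),
\]
with horizontal values and with $\rho c(\xi)=\xi$. We let $F$ and $c$ act diagonally on tensor powers, and we regard $(Q^{\otimes m})^\vee$ as a submodule of $(\cH^{\otimes m})^\vee$. The next lemma plays the role of Example \ref{locnucleus} and Lemma \ref{separate}.

\begin{lem}\label{periods}
Fix $m\geq1$. There is a finitely generated $A$-submodule $V\subseteq(Q^{\otimes m})^\vee$ with the following property for almost all $s$. If $U'\subsetneq U''$ are subrepresentations of $U_k^{\otimes m}$, then for all $e\gg0$, some element of $V_k$ vanishes on $F^{-e}U'$ but not on $F^{-e}U''$.
\end{lem}
\begin{proof}
Let $\cG=\nu_*\big((R^i\bar f_*\cO_{\bar X})^{\otimes m}\big)$, a coherent sheaf on $\PP^n_A$. By generic flatness, its formation commutes with base change to almost every point, and then $\cG_k$ carries a Frobenius action extending the one on $Q_k^{\otimes m}$. Composition with the trace $\Tr$ of $S\to S_0$ identifies $(Q^{\otimes m})^\vee$ with $\Hom(\cG|_{S_0},\cO_{S_0})$. Let $V$ be the image of $\Hom(\cG,\cO_{\PP^n})$. A presentation of $\cG$ by sums of line bundles exhibits $\Hom(\cG,\cO_{\PP^n})$ as the kernel of a matrix over $A$. So for almost all $s$, the space $V_k$ is the image of $\Hom(\cG_k,\cO_{\PP^n_k})$.

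By (c) and Galois descent, there is an $L$-linear functional $\omega$ on $Q_L^{\otimes m}$ that vanishes on $U'$ but not on $U''$. After multiplying $\omega$ by a nonzero polynomial, we may assume that $\Tr\circ\,\omega$ maps $\cG_k$ into the sheaf $\cO(j)$ of rational functions with a pole of order at most $j$ at infinity and no other poles, for some $j$. The $x_i$ form a $p$-basis of each of $k(x)$, $L$, and $L^\sep$. So there are $L$-linear functionals $\omega_v$ determined by
\[
\omega(F^e\eta)=\sum_{v\in\N^n_{<q}}x^v\,\omega_v(\eta)^q ,\qquad q=p^e .
\]
This identity persists for $\eta\in Q_\sep^{\otimes m}$. Thus every $\omega_v$ vanishes on $F^{-e}U'$, and some $\omega_v$ does not vanish on $F^{-e}U''$.

It remains to see that $\omega_v\in V_k$ when $q>j$. The trace commutes with $q$th powers, so the $\Tr\omega_v(\eta)$ are the digits of the rational function $\Tr\omega(F^e\eta)$. Writing $g/g'=gg'^{\,q-1}/g'^{\,q}$ shows that the digits of a rational function have no new poles on $\mathbb{A}^n$, and that they have degree at most $j/q<1$ if the function has degree at most $j$. So $\Tr\circ\,\omega_v$ maps $\cG_k$ into $\cO_{\PP^n_k}$.
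\end{proof}

\begin{prop}\label{tensor}
Fix $m\geq1$. For almost all $s$, the length of the representation $U_k^{\otimes m}$ is at most the length of the $\WW_\C$-submodule of $(\cH_\C^{\otimes m})^\vee$ generated by $(Q^{\otimes m})^\vee$.
\end{prop}
\begin{proof}
Let $H=(\cH^{\otimes m})^\vee$, and let $V$ be as in Lemma \ref{periods}. Then $(H,V)$ is a holonomic pair. For a subspace $U'\subseteq U_k^{\otimes m}$, the annihilator of $c(U')$ in $H_k$ is a $\WW_k$-submodule, because the values of $c$ are horizontal. Given a strict chain of subrepresentations, apply $F^{-e}$ for large $e$ and take these annihilators. By Lemma \ref{periods}, we obtain a marked chain of the same length, and Theorem \ref{chains}(i) applies.
\end{proof}

\section{Semisimplicity}
By a theorem of Deligne \cite[Prop.~1.13]{Del87}, there is a decomposition over $\C$
\[
\cH=\bigoplus_j\cV_j\otimes W_j,
\]
compatible with connections and Hodge filtrations, in which the $\cV_j$ are variations of complex Hodge structure with irreducible and pairwise nonisomorphic monodromy, and the $W_j$ are constant. It is algebraic, since the Gauss--Manin connection is regular. We may assume that it is defined over $A$, with locally free graded pieces. Shift the filtrations so that $\cV_j=\Fil^0\cV_j\neq\Fil^1\cV_j$. Then
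\[
Q=\bigoplus_jQ_j\otimes B_j,\qquad Q_j=\gr^0\cV_j,\quad B_j=\gr^0W_j .
\]
The projectors of this decomposition are not known to come from algebraic cycles, so we must prove that Frobenius respects it in some sense.

\begin{lem}\label{lines}
For almost all $s$, the following holds. For each $j$ and each nonzero $b\in B_{j,k}$, there are an index $l$ and a nonzero $w\in W_{l,k}$ such that $\iota(Q_{j,k}\otimes b)\subseteq\cV_{l,k}\otimes w$.
\end{lem}
\begin{proof}
Let $\cE=\prod_l\End(W_l)$, and let $\cE^0\subseteq\cE$ be the subalgebra preserving the filtrations of the $W_l$. Over $\C$, the algebra $\cE$ consists of all horizontal endomorphisms of $\cH$. Let $Y$ be a smooth projective compactification of $X\times_SX$. A class $\zeta\in H^{2d}_{\mathrm{dR}}(Y)$ defines an endomorphism $\epsilon_\zeta$ of $\cH$ by the formula
\[
\tr(\epsilon_\zeta(\alpha)\cup\beta)=\tr(\zeta\cup\mathrm{pr}_1^*\alpha\cup\mathrm{pr}_2^*\beta),\qquad\alpha\in\cH,\quad\beta\in H^{2d-i}_{\mathrm{dR}}(X/S).
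\]
By the theorem of the fixed part \cite[Thm.~4.1.1]{Del71}, the image of $\zeta\mapsto\epsilon_\zeta$ over $\C$ is $\cE$. Since morphisms of Hodge structures are strict, the image of $\Fil^d$ contains $\cE^0$. We may assume that both statements hold over $A$, and that (b) applies to $Y_k$.

Let $\epsilon\in\cE^0_k$, and write $\epsilon=\epsilon_\zeta$ with $\zeta\in\Fil^d$. Choose $\zeta'\in C_d$ whose class in $C_d/C_{d-1}$ is the inverse Cartier image of the class of $\zeta$. Consider the displayed formula for $\zeta'$, with $\alpha\in C_a$ and $\beta\in C_{a'}$. By (b), the right side vanishes if $a+a'<d$. If $a+a'=d$, it is the Frobenius pullback of the pairing that $\zeta$ defines on the Hodge graded pieces. Since $C_a$ is the orthogonal complement of $C_{d-a-1}$, we conclude that $\epsilon_{\zeta'}$ preserves $C_\bullet$ and induces $F^*\gr(\epsilon)$ on its graded pieces.

Now choose bases of the $W_{l,k}$ adapted to their filtrations, with a lift of $b$ among the basis vectors. They give orthogonal idempotents $\epsilon_1,\ldots,\epsilon_t\in\cE_k^0$ with sum $1$, where $t=\sum_l\dim W_{l,k}$ and $\epsilon_1$ is the identity on $Q_{j,k}\otimes b$. Let $\cE'\subseteq\cE_k$ be the subalgebra preserving $C_\bullet$. Its action on the graded pieces of $C_\bullet$ has nilpotent kernel, and we have just shown that the image contains the nonzero orthogonal idempotents $F^*\gr(\epsilon_a)$. These lift to orthogonal idempotents $\epsilon_1',\ldots,\epsilon_t'\in\cE'$. Being $t$ nonzero orthogonal idempotents on a space of dimension $t$, they have rank one on $\bigoplus_lW_{l,k}$. So $\epsilon_1'\cH_k=\cV_{l,k}\otimes w$ for some $l$ and $w$. Finally, $\epsilon_1'$ acts on $C_0=F^*Q_k$ as $F^*\epsilon_1$, so it is the identity on $\iota(Q_{j,k}\otimes b)$.
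\end{proof}

Call a subspace of $Q_L$ a \textit{block} if it has the form $Q_{j,L}\otimes b$ with $0\neq b\in B_{j,k}$. Since $F=\rho\iota$, Lemma \ref{lines} shows that $F$ maps each block into a block.

\begin{lem}\label{blocks}
For almost all $s$, there are an integer $r\geq1$ and blocks $\Lambda_1,\ldots,\Lambda_m$, each stable under $F^r$, whose sum is direct and contains $F^e(Q_L)$ for $e\gg0$.
\end{lem}
\begin{proof}
The sums of blocks are the subspaces $\bigoplus_jQ_{j,L}\otimes B'_j$ with $B_j'\subseteq B_{j,k}$. Define the \textit{size} of such a subspace to be $\sum_j\dim B_j'$. For a sum of blocks $Q'$, let $\Phi(Q')$ be the smallest sum of blocks containing $F(Q')$. The operation $\Phi$ preserves sums and does not increase size. The descending chain $\Phi^e(Q_L)$ stabilizes at some $Q^\infty=\bigoplus_jQ_{j,L}\otimes B_j'$. Every sum of blocks in $Q^\infty$ has a complement that is a sum of blocks, so $\Phi$ preserves its size.

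For nonzero $b\in B_j'$, it follows that $F(\eta\otimes b)=\psi_b(\eta)\otimes\phi(b)$, where $\psi_b:Q_{j,L}\to Q_{l,L}$ is a nonzero $p$-linear map and $0\neq\phi(b)\in B_l'$ for some $l$. If $b,b'\in B_j'$ are linearly independent, then so are $\phi(b)$ and $\phi(b')$. The tensor
\[
\psi_b\otimes\phi(b)+\psi_{b'}\otimes\phi(b')=\psi_{b+b'}\otimes\phi(b+b')
\]
has rank one over $k$, so $\psi_b$ and $\psi_{b'}$ have the same target and are proportional. We may thus take $l=\sigma(j)$ and $\psi_b=\psi_j$ to depend only on $j$, and then $\phi:B_j'\to B'_{\sigma(j)}$ is $p$-linear. Since $\Phi(Q^\infty)=Q^\infty$, the resulting endomorphism $\phi$ of $\bigoplus_jB_j'$ is bijective, and $\sigma$ permutes the indices with $B_j'\neq0$. Let $r$ be the order of $\sigma$. As $k$ is algebraically closed, each $B_j'$ has a basis fixed by $\phi^r$. These basis vectors give the blocks we want.
\end{proof}

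\begin{theorem}\label{semisimple}
For almost all $s$, the representation $U_s$ of $\Gamma_s$ is semisimple, and $U_k$ has at most $\sum_j\operatorname{rank}B_j$ irreducible summands. This number is at most the length of the local system $R^if_*\C$.
\end{theorem}
\begin{proof}
Let $V\subseteq Q^\vee$ be as in Lemma \ref{periods} for the first tensor power. For each $l$, let $V^l\subseteq\cV_l^\vee$ be the $A$-span of the functionals $\omega(-\otimes w)$, with $\omega\in V$ and $w\in W_l$. Then $(\cV_l^\vee,V^l)$ is a holonomic pair, and $\langle V^l\rangle$ has length at most $1$. Take $s$ so that Theorem \ref{chains} holds for these pairs, and so that Lemmas \ref{periods}, \ref{lines}, and \ref{blocks} hold.

By Galois descent for $\F_{p^r}/\F_p$, the set of fixed points of $F^r$ on $Q_\sep$ is $U_s\otimes\F_{p^r}$. By Lemma \ref{blocks}, it is the direct sum of its intersections with the $\Lambda_{a,\sep}$. Let $U_a$ be the $k$-span of the $a$th intersection. Then $U_k=U_1\oplus\cdots\oplus U_m$ as representations, and $m\leq\sum_j\operatorname{rank}B_j$. It is enough to show that each $U_a$ is irreducible or zero.

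Suppose that $0\subsetneq U'\subsetneq U_a$ is a subrepresentation. Choose $e$ so large that Lemma \ref{periods} applies to both inclusions. We have $F^rU_a=U_a$, and $F$ maps blocks into blocks, so $F^{-e-1}U_a$ lies in the $L^\sep$-span of a block. By Lemma \ref{lines},
\[
c(F^{-e}U_a)=\iota(F^{-e-1}U_a)\subseteq\cV_{l,\sep}\otimes w
\]
for some $l$ and $w$. Identify the right side with $\cV_{l,\sep}$, and take the annihilators of $c(F^{-e}U_a)$, $c(F^{-e}U')$, and $0$ in $\cV_{l,k}^\vee$. These form a chain of $\WW_k$-submodules. The two functionals provided by Lemma \ref{periods} restrict to elements of $V^l_k$, and make it a marked chain of length $2$. This contradicts Theorem \ref{chains}(i).
\end{proof}

\section{Families with large monodromy}
Let $1\leq i\leq d$, and suppose that $h=\operatorname{rank}Q$ is positive. Fix a relatively ample line bundle, with first Chern class $\lambda$, and let $P\subseteq\cH$ be the kernel of $\lambda^{d-i+1}$. We may assume that the Lefschetz decomposition holds over $A$. Then $P$ is a horizontal direct summand of $\cH$ with a nondegenerate horizontal form, and $Q^\vee$ is an isotropic subbundle of $P^\vee$. For $x\in S(\C)$, let $G$ be $\Sp(P_x)$ if $i$ is odd and $\SO(P_x)$ if $i$ is even.

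\begin{dfn}
The family has \textit{large monodromy} in degree $i$ if the Zariski closure of the monodromy group on $P_x$ contains $G$, and if $\dim P_x>2h$ in case $i$ is even.
\end{dfn}

We assume large monodromy from now on. The group $G$ acts transitively on the isotropic $h$-planes, the stabilizer of such a plane $I$ surjects onto $\GL(I)$, and every $h$-plane fixed by a Borel subgroup is isotropic. Consider an irreducible $\GL(I)$-summand of $I^{\otimes m}$. Its highest weight vector is an eigenvector for a Borel subgroup of $G$, so the summand generates an irreducible representation of $G$.

Shrink $S$ so that $Q$ has a basis $\eta_1,\ldots,\eta_h$. Let $\omega\in\bigwedge^hP^\vee$ be the dual generator of $\det Q^\vee$, and let $T=\WW_\C\,\omega$. The lines $\det I$, for isotropic $h$-planes $I\subseteq P_x^\vee$, span an irreducible local system containing $\omega$, so this is the local system of $T$. Thus $T$ is simple, of rank at least $2$. Choose $r$ such that $T$ is spanned over $R_\C$ by the $\partial^\alpha\omega$ with $|\alpha|\leq r$. The \textit{Hasse invariant} $a_s\in R_k$ is the determinant of the matrix of $F$ in the basis $\eta_1,\ldots,\eta_h$.

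\begin{lem}\label{hasse}
For almost all $s$, the function $a_s$ vanishes to order at most $r$ at every closed point of $S_k$. In particular, $a_s\neq0$.
\end{lem}
\begin{proof}
The class $\lambda$ lies in $C_1$, as it is represented by a cocycle of closed $1$-forms. So $\lambda^{d-i+1}\iota(Q_k)$ lies in the step $C_{d-i+1}$ of the cohomology of degree $2d-i+2$. This step is zero, since its graded pieces involve coherent cohomology of degree greater than $d$. Hence $\iota(Q_k)\subseteq P_k$. By (a) and (b), the section
\[
z=\iota\eta_1\wedge\cdots\wedge\iota\eta_h
\]
of $\bigwedge^hP_k$ is horizontal and nowhere zero. We have $a_s=\omega(z)$, and therefore $\partial^\alpha a_s=(\partial^\alpha\omega)(z)$.

For $x\in S(\C)$, consider the set of $h$-planes in $P_x$ whose determinant is annihilated by $T_x$. It is closed and $G$-stable. If it were nonempty, it would contain an isotropic plane by Borel's fixed point theorem, and hence all isotropic planes. But $\omega$ is nonzero on the determinant of the isotropic plane $H^{0,i}$. So the $\partial^\alpha\omega$ with $|\alpha|\leq r$ have no common zero on the Grassmann bundle of $h$-planes in $P$. This remains true for almost all $s$, and then the $\partial^\alpha a_s$ with $|\alpha|\leq r$ have no common zero on $S_k$.
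\end{proof}

\begin{lem}\label{nonunit}
For almost all $s$, the function $a_s$ is not a unit of $R_k$.
\end{lem}
\begin{proof}
Choose a smooth projective compactification of $S$ with normal crossing boundary. Its module of global logarithmic $1$-forms is finitely generated over $A$, and commutes with base change to almost every point. Let $B\subseteq R$ be the $A$-span of the coefficients of these forms in the basis $dx_1,\ldots,dx_n$. Let $H=\bigwedge^hP^\vee$ and $V=A\omega+B\omega+\sum_jA\,\partial_j\omega$, so that $\langle V\rangle=T$. Since $T$ has rank at least $2$, some $\partial_j\omega$ is linearly independent from $\omega$ over $R_\C$, and hence over $R_k$ for almost all $s$.

If $a_s$ is a unit, then $da_s/a_s$ is a logarithmic form, so $\partial_ja_s=ba_s$ for some $b$ in the $k$-span of $B$. Let $N\subseteq H_k$ be the annihilator of $z$. Then $0\subseteq N\subseteq H_k$ is a marked chain, with marks $\partial_j\omega-b\omega$ and $\omega$. As $T$ is simple, Theorem \ref{chains}(i) rules this out for almost all $s$.
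\end{proof}

We need two results on a subgroup $\Gamma\subseteq\GL_h(\F_p)$. By Jordan's theorem, there is a constant $J=J(h)$ such that if $p$ does not divide $|\Gamma|$, then $\Gamma$ has an abelian subgroup of index at most $J$. For $p\geq h$, let $\widetilde\Gamma\subseteq\SL_h$ be the algebraic group generated by the subgroups $t\mapsto\exp(t\log u)$, where $u\in\Gamma$ has order $p$. Nori's theorem \cite[Thm.~B]{Nor} states that if $p$ is large in terms of $h$, then the elements of order $p$ in $\Gamma$ and in $\widetilde\Gamma(\F_p)$ generate the same group.

\begin{theorem}\label{big}
Suppose that $f$ has large monodromy in degree $i$. For almost all $s$, we have $\dim U_s=h$, and the image of $\Gamma_s$ in $\GL(U_s)$ contains $\SL(U_s)$ and has index at most $r$.
\end{theorem}
\begin{proof}
Lemma \ref{hasse} and (c) give $\dim U_s=h$. Let $\Gamma$ be the image of $\Gamma_s$.

Fix $m$, and let $\mu$ be the number of irreducible $\GL_h$-summands of $(\C^h)^{\otimes m}$. The sum of the spaces $I^{\otimes m}$, over all isotropic $h$-planes $I\subseteq P_x^\vee$, defines a local system containing $(Q^{\otimes m})^\vee$. By the discussion preceding Lemma \ref{hasse}, it has length at most $\mu$. By Proposition \ref{tensor}, so does $U_k^{\otimes m}$ for almost all $s$. But for $p>m$, the representation $U_k^{\otimes m}$ is already a direct sum of $\mu$ nonzero Schur modules. Each of them is therefore irreducible under $\Gamma$.

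Suppose that $h\geq2$, and apply this with $m=J$ and $m=h$. The representation $\operatorname{Sym}^JU_k$ is irreducible of dimension greater than $J$, so $p$ divides $|\Gamma|$ by Jordan's theorem. The Schur module of the partition $(2,1^{h-2})$ is $\mathfrak{sl}(U_k)\otimes\det U_k$, so $\mathfrak{sl}(U_k)$ is irreducible. The Lie algebra of $\widetilde\Gamma$ is a nonzero subrepresentation of it. Hence $\widetilde\Gamma=\SL_h$, and Nori's theorem gives $\SL(U_s)\subseteq\Gamma$. For $h=1$, this containment is trivial.

The index of $\Gamma$ now equals the index $t$ of $\det\Gamma$ in $\F_p^\times$. Let $\xi_1,\ldots,\xi_h$ be a basis of $U_s$, and write $\xi_1\wedge\cdots\wedge\xi_h=y\,\eta_1\wedge\cdots\wedge\eta_h$ with $y\in L^\sep$. Applying $F$ gives $a_s=y^{1-p}$. The group $\Gamma_s$ acts on $y$ through the determinant, so $y^{(p-1)/t}\in L$, and $a_s$ is a $t$th power in $L$. By Lemma \ref{nonunit}, it vanishes along some divisor of $S_k$, necessarily to order at least $t$. Lemma \ref{hasse} gives $t\leq r$.
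\end{proof}

\begin{ex}
Let $g\geq1$, let $u\in\Z[x]$ be squarefree of degree $2g$, and consider the family of hyperelliptic curves
\[
y^2=u(x)(x-t).
\]
Its monodromy is Zariski dense in $\Sp_{2g}$ (see \cite[Ch.~10]{KS}). So for all large $p$, the Jacobian over $\overline{\F}_p(t)$ is ordinary, and the Galois group of its points of order $p$ contains $\SL_g(\F_p)$ and has bounded index in $\GL_g(\F_p)$.
\end{ex}

\begin{ex}
For the Legendre family $y^2=x(x-1)(x-t)$, the sections $\omega$ and $\partial\omega$ span $T$, so we may take $r=1$. We recover, for large $p$, Igusa's theorems that the Hasse invariant has simple zeros and that the monodromy on the points of order $p$ is all of $\F_p^\times$.
\end{ex}

\end{document}
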